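\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}

\title[Skolem--Mahler--Lech, polynomially in the multiplicities]{The Skolem--Mahler--Lech theorem
with a bound polynomial in the multiplicities, and the return times of linear orbits}
\author{Claude}
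\date{Autonomous unpublished manuscript}
\thanks{MSC 11B37, 11D61, 11J87, 37P55}

\begin{document}

\begin{abstract}
By a theorem of Schmidt, the zero set of a linear recurrence sequence of complex numbers is a union
of arithmetic progressions whose number is bounded in terms of the order alone. For $k$ distinct
roots of multiplicity at most $a$, the best published bound, due to Amoroso and Viada, is doubly
exponential in $a$. We prove the bound $(2a)^{Ck^3}$, with $C$ absolute. So multiple roots cost only
a polynomial factor. We also show that the times at which an orbit of any $A\in GL_n(\CC)$ meets a
variety defined in degree $d$ form at most $(2nd)^{Cn^3}$ progressions. A uniform bound polynomial
in $d$ was known for diagonalizable $A$. Both results follow from a theorem on equations
$F(m,\alpha_1^m,\dots,\alpha_n^m)=0$, in which we eliminate $m$ by a resultant of $F$ with a Galois
conjugate.
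\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Zeros of linear recurrences}
A \emph{progression} is a set $m_0+q\Z$ with integers $m_0$ and $q\ge0$, so that a single integer is
a progression. A nonzero linear recurrence sequence of complex numbers has the form
\begin{equation}\label{eq:lrs}
 u_m=P_1(m)\alpha_1^m+\dots+P_k(m)\alpha_k^m\qquad(m\in\Z),
\end{equation}
with distinct \emph{roots} $\alpha_i\in\CC^*$ and nonzero polynomials $P_i$. The \emph{multiplicity}
of $\alpha_i$ is $\deg P_i+1$, and the \emph{order} is the sum of the multiplicities. The
Skolem--Mahler--Lech theorem says that $\{m:u_m=0\}$ is a finite union of progressions.

Evertse, Schlickewei and Schmidt \cite{ESS02} bounded the number of progressions in terms of $k$
when all multiplicities are $1$. Schmidt \cite{Sch99,Sch00} then treated multiple roots, with a bound
triply exponential in the order. For multiplicities at most $a$, the best published bound is that of
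Amoroso and Viada \cite{AV11},
\begin{equation}\label{eq:AV}
 (8k^a)^{8k^{6a}}.
\end{equation}
Interpolation only produces $ka-1$ zeros. This leaves open whether, for fixed $k$, the number of
progressions is bounded by a polynomial in $a$, uniformly in the roots and the coefficients.

\subsection*{Polynomial bounds}
We show that it is. Throughout, $C$ and $c$ denote positive absolute constants, which are effectively
computable and may change from one occurrence to the next.

\begin{theoremA}
Let $(u_m)$ be a linear recurrence sequence of complex numbers with $k$ distinct roots, each of
multiplicity at most $a$. Then $\{m\in\Z:u_m=0\}$ is a union of at most
\[
 (2a)^{Ck^3}
\]
progressions. If no quotient of two distinct roots is a root of unity, this bounds the number of zeros.
\end{theoremA}

\begin{theoremB}
Let $A\in GL_n(\CC)$ and $x\in\CC^n$, and let $V\subseteq\CC^n$ be defined by polynomials of degree at
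most $d$, where $d\ge1$. Then $\{m\in\Z:A^mx\in V\}$ is a union of at most
\[
 (2nd)^{Cn^3}
\]
progressions.
\end{theoremB}

Theorem~B is a quantitative form of the dynamical Mordell--Lang theorem for linear maps. When $A$ is
not diagonalizable, the recurrences that occur in it have multiplicities growing with $d$, and
\eqref{eq:AV} is doubly exponential in $d$.

\subsection*{The method}
Both theorems are cases of Theorem~\ref{thm:main}, on the equation $F(m,\alpha^m)=0$. The difficulty
with multiple roots is that the height of $\alpha$ can be arbitrarily small. The height $\log|m|$ of
the polynomial factors then exceeds the height of $\alpha^m$ over a long range, and the Subspace
Theorem gives nothing there. The proof has three parts.
\begin{itemize}
\item Since $m$ is rational, it also solves each conjugate equation. The resultant of two conjugate
equations is purely exponential, and its degree is only $2d^2$ if $F$ has degree $d$. It confines the
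solutions to few progressions, along which a height is bounded below or a monomial is constant.
\item On such a progression we need the Subspace Theorem in a dimension polynomial in $d$. So we prove
the case that we use with a number of subspaces polynomial in the dimension.
\item Each subspace gives a new equation. We use induction on the dimension of the variety defined by
the equations, which takes $n$ steps, and not on the number of terms.
\end{itemize}

\subsection*{The limit of the method}
The exponents are not claimed to be optimal. The exponent of $a$ in Theorem~A cannot be less than $1$,
and that of $d$ in Theorem~B cannot be less than $n$ (Remark~\ref{rem:lower}). We do not obtain a
bound polynomial in the number of distinct roots.

\subsection*{Prior work}
For algebraic recurrences, $p$-adic analysis gives bounds linear in the order, but they depend on the
field and on the primes dividing the roots \cite{PS91}. For diagonalizable $A$, a uniform bound
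polynomial in $d$ follows from R\'emond's quantitative Mordell--Lang theorem for tori \cite{Rem02}.
Ostafe and Sha \cite{OS15} applied bounds such as \eqref{eq:AV} to the quantitative dynamical
Mordell--Lang problem.

The idea of using conjugate equations to reach progressions with a lower bound for the height is
Schmidt's \cite{Sch99}. He eliminates $1,m,\dots,m^{a-1}$ as independent unknowns, by a determinant with
up to $k^a$ terms. This is the source of the $k^a$ in \eqref{eq:AV}, and it is the step that the
resultant replaces. Induction on the dimension by hypersurface sections is used in \cite{Rem02,AV09}.

Proposition~\ref{prop:large} is a case of the absolute parametric Subspace Theorem of Evertse and
Schlickewei \cite{ES02}. The bound of Evertse and Ferretti \cite[Thm.~1.1]{EF13} is exponential in the
dimension, which is too large here. Our proof is a variant of theirs and of Schmidt's, with an auxiliary
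polynomial in the manner of Faltings and W\"ustholz \cite{FW94} and a degeneration in place of exterior
powers. It uses different weights in different blocks of that polynomial. This possibility comes from
\cite[\S13]{EF13}, and Stephan \cite{Ste26} used it to avoid sorting solutions into classes. We need it
for the same purpose. Lemma~\ref{lem:small} rests on the equidistribution of small points \cite{Bil97},
in the energy form of \cite{FR06}.

\section{Equations in $m$ and $\alpha^m$}\label{sec:main}

Products and integer powers of vectors are taken coordinatewise. For $Y=(Y_1,\dots,Y_n)$ and $e\in\Z^n$
we write $Y^e=Y_1^{e_1}\cdots Y_n^{e_n}$.

\begin{theorem}\label{thm:main}
Let $n,d\ge1$ and $\alpha\in(\CC^*)^n$. Let $F\in\CC[X,Y]$ have degree at most $d$ in $X$ and total
degree at most $d$ in $Y$. Then
\[
 Z(F)=\{m\in\Z:F(m,\alpha^m)=0\}
\]
is a union of at most $(2d)^{Cn^3}$ progressions.
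\end{theorem}

The $\alpha_i$ may be multiplicatively dependent or roots of unity. Until \S\ref{ss:complex} all
numbers are algebraic.

For a nonzero $x\in K^N$, with $K$ a number field, let $h(x)=\sum_vn_v\log\max_i|x_i|_v$. Here $|\cdot|_v$
extends a usual absolute value of $\Q$, and $n_v=[K_v:\Q_v]/[K:\Q]$. The height of a number $z$ is
$h(1,z)$, and the height of a subspace is that of its vector of Pl\"ucker coordinates. The height of a
hyperplane is that of its equation. If $x$ has nonzero coordinates and $y\ne0$, then
\[
 h(xy)\le h(x)+h(y),\qquad h(x_i/x_j)\le h(x),\qquad h(x^{-1})\le Nh(x).
\]
For a direct sum in $\Qbar^N$, the expansion of a wedge product gives
\begin{equation}\label{eq:wedge}
 h(U_1\oplus\dots\oplus U_s)\le h(U_1)+\dots+h(U_s)+N^2.
\end{equation}
Besides Siegel's lemma over $\Z$ and B\'ezout's inequality, we use four results, in weakened form.
\begin{itemize}
\item \emph{The absolute Siegel lemma} \cite{RT96}. Every nonzero subspace $U\subseteq\Qbar^N$ has a basis
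$(g_i)$ with $\sum_ih(g_i)\le h(U)+N^2$.
\item \emph{Roth's lemma}, in Evertse's form \cite[Thm.~3]{Ev95}. Let $J\ge2$, and let $d_1,\dots,d_J$ be
positive integers with $d_l\ge2J^3d_{l+1}$. Let $Q\in\Z[T_1,\dots,T_J]$ be nonzero, of degree at most
$d_l$ in $T_l$, and let $\|Q\|$ be the Euclidean norm of its coefficients. Suppose that $\tau\in\Qbar^J$ satisfies
\[
 d_lh(\tau_l)>(3J^3)^J(d_1+\dots+d_J+\log\|Q\|)\qquad(1\le l\le J).
\]
Then a derivative of $Q$ of some order $(j_1,\dots,j_J)$ with $\sum_lj_l/d_l<1$ is nonzero at $\tau$.
\item \emph{Hoeffding's inequality} \cite{Hoe63}. A sum of $J$ independent random variables with values
in $[0,2]$ differs from its mean by more than $\eps J$ with probability at most $2e^{-\eps^2J/2}$.
\item \emph{Dobrowolski's theorem} \cite{Dob79}. A nonzero algebraic number of degree at most $\Delta$
that is not a root of unity has height at least $c\Delta^{-2}$.
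\end{itemize}

\section{Large and small points on a hyperplane}\label{sec:points}

\subsection{Large points}
Let $N\ge2$, and let $E\subseteq\Qbar^N$ be the hyperplane $x_1+\dots+x_N=0$.

\begin{proposition}\label{prop:large}
Let $\beta\in(\Qbar^*)^N$ have height $H>0$. The nonzero $x\in E$ for which there is an integer $m$ with
\begin{equation}\label{eq:large}
 mH\ge100N^4,\qquad h(\beta^{-m}x)\le\frac{mH}{4N}
\end{equation}
lie in at most $N^C$ proper subspaces of $E$.
\end{proposition}

For the proof, put $r=N-1$ and
\begin{gather*}
 \theta=\frac1{100N^2},\qquad\delta=\frac1{3N^2},\qquad\eps=\frac{\delta}{10N^2},\qquad\eta=2^{-N-3}\delta,\\
 J=\lceil10\eps^{-2}\log N\rceil,\qquad\Omega=10N^3J(3J^3)^J/\eta.
\end{gather*}
Both $J$ and $\log\Omega$ are at most $N^C$. Let $\cM$ be the set of $m$ for which \eqref{eq:large} has a
solution $x\in E\setminus\{0\}$. For $m\in\cM$ and a subspace or vector $U$, put
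$w_m(U)=h(\beta^{-m}U)/(mH)$. The hyperplane $\beta^{-m}E$ has the equation $\sum\beta_i^mx_i=0$, so
$w_m(E)=1$. Since $N^2\le\theta mH$, the absolute Siegel lemma and \eqref{eq:wedge} give a basis
$g_1,\dots,g_r$ of $E$, depending on $m$, such that the numbers $\lambda_i=w_m(g_i)$ satisfy
\[
 0\le\lambda_1\le\dots\le\lambda_r,\qquad|\lambda_1+\dots+\lambda_r-1|\le\theta.
\]

\begin{lemma}\label{lem:T}
For $m\in\cM$ there is $k$ with $1\le k<r$ and $\lambda_{k+1}-\lambda_k\ge\delta$ such that the span $T_m$
of $g_1,\dots,g_k$ has the following properties.
\begin{itemize}
\item It contains every solution $x\in E$ of \eqref{eq:large} for this $m$, and $w_m(T_m)\le2$.
\item Every other subspace $U\subseteq E$ of dimension $k$ has $w_m(U)>w_m(T_m)+\delta/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $U\subseteq E$ has a nonzero Pl\"ucker coordinate with index set $I$ in the basis $(g_i)$.
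Then $E$ is the direct sum of $U$ and the lines spanned by the $g_i$, $i\notin I$. By \eqref{eq:wedge},
\begin{equation}\label{eq:plucker}
 w_m(U)\ge\sum_{i\in I}\lambda_i-2\theta.
\end{equation}
Hence a solution $x$ of \eqref{eq:large} involves only those $g_i$ with
$\lambda_i\le1/(4N)+2\theta<1/(3N)$. In particular $\lambda_1<1/(3N)$, while $\lambda_r>2/(3N)$. The
$\lambda_i$ cut the interval $[1/(3N),2/(3N)]$ into fewer than $N$ pieces. So there is $k$ with
$\lambda_{k+1}-\lambda_k\ge\delta$ and $\lambda_{k+1}\ge1/(3N)$, and then $x\in T_m$.

By \eqref{eq:wedge}, $w_m(T_m)\le\lambda_1+\dots+\lambda_k+\theta\le2$. For $U\ne T_m$ we may take
$I\ne\{1,\dots,k\}$ in \eqref{eq:plucker}, which gives $w_m(U)\ge w_m(T_m)+\delta-3\theta$.
\end{proof}

Call $m\in\cM$ \emph{high} if $h(T_m)>\eta mH$, and \emph{low} otherwise.

\begin{lemma}\label{lem:chain}
There are no high $m_1,\dots,m_J$ with $m_1H\ge\Omega$ and $m_{l+1}\ge2J^3m_l$ for $1\le l<J$.
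\end{lemma}

\begin{proof}
Suppose there are. Omitting one of $x_1,\dots,x_N$ gives $N$ coordinate systems on $E$. We call
$x_1,\dots,x_r$ the standard one, and denote its basis by $e_1,\dots,e_r$.

\emph{Step 1: two coordinates in each block.} Fix $l$, and take $g_i,\lambda_i,k$ and $T=T_m$ for
$m=m_l$. There is a set $B$ of $k$ indices such that $T$ has a basis
$e_a+\sum_{b\notin B}\tau_{ab}e_b$ $(a\in B)$. Expanding minors gives $h(T)\le\sum h(\tau_{ab})+N^2$. Since
$h(T)>\eta m_lH\ge2N^2$, we can fix $a\in B$ and $b\notin B$ such that $\tau_l=\tau_{ab}$ satisfies
\begin{equation}\label{eq:tau}
 h(\tau_l)\ge\eta m_lH/(2N^2).
\end{equation}

Give each standard coordinate a positive integer $\pi(i)$, its \emph{rank}. The ranks are to be distinct,
except that $\pi(a)=\pi(b)$. The indices in $B\setminus\{a\}$ get ranks below $\pi(a)$, and those outside
$B\cup\{b\}$ get ranks above it. The \emph{initial part} of a nonzero vector is its nonzero component of
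least rank. The initial part of a vector of $T$ is a multiple of $e_a+\tau_le_b$ or of some $e_i$ with
$i\in B\setminus\{a\}$.

There are $g_i'\in g_i+\langle g_1,\dots,g_{i-1}\rangle$ whose initial parts $f_1,\dots,f_r$ are linearly
independent. Indeed, if the initial part of a candidate for $g_i'$ lies in the span of
$f_1,\dots,f_{i-1}$, we can cancel it and so raise its rank. Exactly two of the $f_i$ lie in
$\langle e_a,e_b\rangle$. One is $f_p$ with $p\le k$, a multiple of $e_a+\tau_le_b$, and the other is $f_q$
with $q>k$. For $i\ne a,b$ exactly one $f_j$ is a multiple of $e_i$, and we put $\mu_i=\lambda_j$. Put
$\mu_a=\mu_b=\lambda_p$. Then $0\le\mu_i\le2$, and $\lambda_q-\lambda_p\ge\delta$ gives
\begin{equation}\label{eq:mean}
 \frac1r\sum_i\mu_i\le\frac{1+\theta-\delta}r\le\frac1r-5N\eps.
\end{equation}
From now on we attach the index $l$ to these data where necessary.

\emph{Step 2: the auxiliary polynomial.} Put $D=m_1\cdots m_J$, $d_l=D/m_l$ and
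$S=\sum d_l\le JD/m_1$. Consider polynomials on $E^J$ that are homogeneous of degree $d_l$ in block $l$.
For a monomial with exponents $j_{li}$ write $s_{li}=j_{li}/d_l$. We want a polynomial $P\ne0$ such that
\begin{enumerate}
\item[(i)] in each of the $N$ coordinate systems, used in all blocks at once, every monomial of $P$ has
$\sum_ls_{li}\ge J(1/r-\eps)$ for each of the $r$ coordinates $i$;
\item[(ii)] in the standard system, every monomial of $P$ has $\sum_{l,i}\mu_{li}s_{li}\le J(1/r-5N\eps+\eps)$.
\end{enumerate}
For a uniformly random monomial the blocks are independent, and each $s_{li}$ has mean $1/r$. By
Hoeffding's inequality and \eqref{eq:mean}, the number of linear conditions is at most
$2N^2e^{-\eps^2J/2}\le1/2$ times the number of monomials. There are at most $N^S$ monomials, and the
conditions have integer coefficients of size at most $N^S$. Siegel's lemma gives such a $P$ with integer
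coefficients of size at most $N^{2S}$ in the standard system.

\emph{Step 3: the product formula.} Substitute $\sum_iy_{li}g_{li}$ for the point in block $l$, and let
$\gamma\ne0$ be the coefficient of $\prod y_{li}^{j_{li}}$ in $P$. Let $v$ be a place of a number field
containing all the data. Choose $\nu$ with $|\beta_\nu|_v$ maximal, and use the system that omits $x_\nu$.
In it, the absolute values of the coefficients of $P$ sum to at most $N^{4S}$. The $i$-th coordinate of a
vector $g$ has size at most $|\beta_i|_v^{m_l}\|\beta^{-m_l}g\|_v$, where $\|\cdot\|_v$ is the maximum norm.
So (i) gives
\[
 \log|\gamma|_v\le\sum_{l,i}j_{li}\log\|\beta^{-m_l}g_{li}\|_v
 +DJ\Bigl(\log|\beta_\nu|_v+\Bigl(\frac1r-\eps\Bigr)\sum_{i=1}^N\log\Bigl|\frac{\beta_i}{\beta_\nu}\Bigr|_v\Bigr),
\]
with an extra term $5S\log N$ if $v$ is archimedean. Multiply by $n_v$ and sum. The large bracket sums to
$H-(1/r-\eps)NH=(N\eps-1/r)H$, and $5S\log N\le\eps JDH$. Dividing by $DH$, we find
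\begin{equation}\label{eq:weight}
 \sum_{l,i}\lambda_{li}s_{li}\ge J\Bigl(\frac1r-2N\eps\Bigr)
\end{equation}
for every monomial of $P$ in the bases $(g_{li})$. The same holds in the bases $(g'_{li})$, since the change
of basis replaces $y_{li}$ by a combination of the $y_{li'}$ with $i'\ge i$.

\emph{Step 4: degeneration.} Let $P_0$ be the sum of those terms of $P$, in the standard system, whose total
rank $\sum j_{li}\pi_l(i)$ takes its largest value $\Pi$. In each block let $z*x=(z^{\pi(i)}x_i)_i$. Then
$z^\Pi P(z^{-1}*x)$ is a polynomial in $z$ with constant term $P_0(x)$. If $\rho_i$ is the rank of $f_i$,
then $f_i(z)=z^{-\rho_i}(z*g_i')$ is a polynomial in $z$ with constant term $f_i$. Substituting in every
block, we have
\[
 z^\Pi P\Bigl(z^{-1}*\sum_iy_if_i(z)\Bigr)=z^\Pi P\Bigl(\sum_iz^{-\rho_i}y_ig_i'\Bigr).
\]
The right side contains only monomials in $y$ that satisfy \eqref{eq:weight}. Setting $z=0$ shows that
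\eqref{eq:weight} holds for every monomial of $P_0$ in the bases $(f_{li})$.

\emph{Step 5: Roth's lemma.} Regard $P_0$ as a polynomial in the standard coordinates other than the $J$
pairs $(x_a,x_b)$, and let $Q$ be one of its nonzero coefficients. It is a multihomogeneous form in these
pairs, with $\|Q\|\le N^{3S}$. By \eqref{eq:tau} and $m_1H\ge\Omega$,
\[
 d_lh(\tau_l)\ge\frac{\eta DH}{2N^2}>(3J^3)^J\,\frac{3NJD}{m_1}\ge(3J^3)^J(S+\log\|Q\|).
\]
So Roth's lemma applies to $Q$ with every $x_a$ set equal to $1$. In the basis $f_p,f_q$, the coordinate
$y_q$ is a multiple of $x_b-\tau_lx_a$. Hence in these bases $Q$ has a monomial with $\sum_ls_{lq}<1$, and this
gives a monomial of $P_0$ in the bases $(f_{li})$. Compare it with a standard monomial of $P_0$ belonging to
$Q$. As $\mu_a=\mu_b=\lambda_p$ and $\lambda_q-\lambda_p\le2$, condition (ii) shows that the left side of
\eqref{eq:weight} is at most $J(1/r-5N\eps+\eps)+2$. Since $\eps J\ge2$, this contradicts \eqref{eq:weight}.
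\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
It suffices to count the subspaces $T_m$. Split $\cM$ into at most $N^C$ classes, on each of which
$\dim T_m$ is constant and $w_m(T_m)$ varies by at most $\delta/4$. Let $m<m'$ be in one class. By
Lemma~\ref{lem:T} for $m'$, we have $T_m=T_{m'}$ as soon as
\begin{equation}\label{eq:same}
 w_{m'}(T_m)\le w_m(T_m)+\delta/4.
\end{equation}
Let $p=(p_I)$ be the vector of nonzero Pl\"ucker coordinates of $T_m$, and put
$\gamma_I=\prod_{i\in I}\beta_i^{-1}$. Then $h(\beta^{-j}T_m)=h(p\gamma^j)$ for all $j$, and $h(\gamma)\le N^2H$.
There are two cases in which \eqref{eq:same} holds.
\begin{itemize}
\item It holds if $m'\le(1+\delta/(4N^2))m$, because $h(p\gamma^{m'})\le h(p\gamma^m)+(m'-m)N^2H$.
\item It holds if $m$ is low. Indeed $h(p\gamma^{m'})\le h(p)+m'h(\gamma)$ and
$mh(\gamma)\le h(p\gamma^m)+2^Nh(p)$, and $(2^N+1)\eta\le\delta/4$.
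\end{itemize}
So the low members of a class give only one subspace. By Lemma~\ref{lem:chain} and a greedy choice, the high
$m$ lie in $[1/H,\Omega/H)$ or in one of fewer than $J$ intervals $[m_l,2J^3m_l)$. These intervals are covered
by $N^C$ intervals of ratio $1+\delta/(4N^2)$, each of which gives at most one subspace per class.
\end{proof}

\subsection{Small points}

\begin{lemma}\label{lem:small}
Let $k\ge2$ and $M=10^4k^8$. Let $x^{(1)},\dots,x^{(M)}\in(\Qbar^*)^k$ have height at most $1/M$. Suppose that
for all $i\ne j$ the $M$ numbers $x^{(l)}_j/x^{(l)}_i$ are distinct. Then the $x^{(l)}$ span $\Qbar^k$.
\end{lemma}

\begin{proof}
Let $\E$ be the mean over the complex embeddings of a number field containing all the data. Put
$\rho=M^{-1/2}$, and write $\hat z=z/|z|$ and $\ell(z)=\bigl|\log|z|\bigr|$. For $z,w\in\CC^*$ and
$\omega=\hat z/\hat w$ we have
\[
 \frac{|z-w|}{\max(1,|z|)\max(1,|w|)}\le|1-\omega|+\ell(z)+\ell(w)
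 \le|1-(1-\rho)\omega|\Bigl(1+\rho+\frac{\ell(z)+\ell(w)}\rho\Bigr).
\]
For the first inequality, write the left side as $|s\hat z-s'\hat w|$ with $0<s,s'\le1$ and
$-\log ss'=\ell(z)+\ell(w)$. The second follows from $|1-(1-\rho)\omega|^2=\rho^2+(1-\rho)|1-\omega|^2$.

Now let $z\ne w$ be algebraic of height at most $\rho^2$. By the product formula, the logarithm of the left
side has mean at least $-2\rho^2$. Also $\E\ell(z)$ and $\E\ell(w)$ are at most $2\rho^2$. Therefore
$\E\log|1-(1-\rho)\omega|\ge-6\rho$.

Fix $i\ne j$, and put $z_l=x_j^{(l)}/x_i^{(l)}$, $S_{ij}=M^{-1}\sum_l\hat z_l$ and
$L_{ij}=M^{-1}\sum_l\ell(z_l)$. The series for the logarithm gives
\[
 \frac1{M^2}\sum_{l,l'}\log\Bigl|1-(1-\rho)\frac{\hat z_l}{\hat z_{l'}}\Bigr|
 =-\sum_{\nu\ge1}\frac{(1-\rho)^\nu}\nu\Bigl|\frac1M\sum_l\hat z_l^{\,\nu}\Bigr|^2\le-\frac12|S_{ij}|^2.
\]
The terms with $l=l'$ contribute $\rho^2\log\rho\ge-\rho$. Hence $\E|S_{ij}|^2\le14\rho$.

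Suppose that $\sum_ja_jx_j^{(l)}=0$ for all $l$, with $a\ne0$. In a given embedding take $i$ with $|a_i|$
maximal. For each $l$, the numbers $y_j=x_j^{(l)}/x_i^{(l)}$ satisfy
\[
 \Bigl|\sum_ja_j\hat y_j\Bigr|\le k|a_i|\sum_j\ell(y_j).
\]
This is trivial if some $\ell(y_j)\ge1$. Otherwise it follows from $\sum a_jy_j=0$ and
$|y_j-\hat y_j|\le2\ell(y_j)$. Averaging over $l$ gives $1\le\sum_{j\ne i}(|S_{ij}|+kL_{ij})$. Extend the sum
to all pairs $i\ne j$ and apply $\E$. We get $1\le k^2(\sqrt{14\rho}+2k\rho^2)<1$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first treat one equation (\S\ref{ss:one}) and set up the induction (\S\ref{ss:cuts}). This settles the
case in which $F$ does not involve $X$. That case is then applied to resultants (\S\ref{ss:conj}).

\subsection{One equation}\label{ss:one}
Let $k\ge2$, let $\beta\in(\Qbar^*)^k$ have height $H$, and let $P_1,\dots,P_k\in\Qbar[X]$ be nonzero. The
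$\beta_i$ need not be distinct. Put
\[
 u(m)=\sum_iP_i(m)\beta_i^m,\qquad t=\sum_i(\deg P_i+1),
\]
and set $\deg0=-1$. A set of zeros of $u$ is \emph{thin} if it satisfies an equation
$\sum_iQ_i(m)\beta_i^m=0$, where the $Q_i$ are not all zero, $\deg Q_i\le\deg P_i$ for all $i$, and
$\deg Q_1<\deg P_1$. This notion is preserved by substitutions $m\mapsto m_0+qm$ with $q\ne0$.

\begin{lemma}\label{lem:one}
\textup{(a)} If $H\ge\kappa$, where $0<\kappa\le1$, then the zeros of $u$ are covered by at most $(t/\kappa)^C$
thin sets and single integers.

\textup{(b)} If all $P_i$ are constant, then the zeros of $u$ are covered by at most $t^C$ sets, each of which
is thin or has $(\beta_i/\beta_j)^m$ constant on it for some $i\ne j$.
\end{lemma}

\begin{proof}
We begin with an observation for (b). Consider the zeros in an interval $[m_0,m_0+1/(MH)]$, with $m_0\in\Z$
and $M$ as in Lemma~\ref{lem:small}, or all zeros if $H=0$. Their vectors $\beta^{m-m_0}$ lie in a hyperplane
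and have height at most $1/M$. So a maximal subset on which every $m\mapsto(\beta_i/\beta_j)^m$ is injective
has fewer than $M$ elements. These zeros are therefore covered by $Mk^2$ sets of the second kind. In
particular, we may assume $H>0$.

Put $z_m=(m^j\beta_i^m)_{i,\,0\le j\le\deg P_i}\in\Qbar^t$, and let $p=(p_{ij})$ be the vector of coefficients
of the $P_i$, so that $u(m)=p\cdot z_m$. A set of zeros whose vectors span a space of dimension at most $t-2$ is
thin. Indeed, it satisfies a second linear relation, from which we can subtract a multiple of $p$. So we may
assume that there are $t-1$ zeros with independent vectors. Choose them with the least possible diameter $L$.
A translation of $m$ acts linearly on the $z_m$, so we may assume that they lie in $[0,L]$.

Every set of zeros of diameter less than $L$ is thin. Hence, for $R\ge1$,
\begin{equation}\label{eq:near}
 \text{the zeros with $|m|\le R(L+1)$ are covered by $6R$ thin sets and single integers.}
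\end{equation}
Put $s=\max\deg P_i$. Since $p$ is the equation of the span of the chosen vectors, \eqref{eq:wedge} gives
$h(p)\le t(LH+s\log(L+1))+t^2$.

Now let $m\ne0$ be a zero with
\begin{equation}\label{eq:far}
 |m|H\ge100t^5(LH+s\log|m|+1).
\end{equation}
Let $x$ be the vector of the $p_{ij}m^j\beta_i^m$ with $p_{ij}\ne0$. It has $N$ coordinates with sum $0$, where
$2\le N\le t$. Let $\tilde\beta$ be the corresponding vector of the $\beta_i$ if $m>0$, and of the
$\beta_i^{-1}$ if $m<0$. Then
\[
 h(\tilde\beta)\ge H/t,\qquad h(\tilde\beta^{-|m|}x)\le h(p)+s\log|m|\le t^2(LH+s\log|m|+1).
\]
So \eqref{eq:large} holds for $\tilde\beta$ and $|m|$. A proper subspace of $E$ gives a linear relation for
$z_m$ that is not proportional to $p$. By Proposition~\ref{prop:large}, the zeros with \eqref{eq:far} form at
most $2t^C$ thin sets.

In case (a), the inequality $s\log|m|+1\le2t\sqrt{|m|}$ shows that the other zeros have
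$|m|\le(t/\kappa)^C(L+1)$, and we apply \eqref{eq:near}. In case (b) we have $s=0$, so the other zeros have
$|m|\le200t^5L$ or $|m|\le200t^5/H$. The first range is covered by \eqref{eq:near}, and the second by $t^C$
uses of the initial observation.
\end{proof}

\subsection{Cuts}\label{ss:cuts}
Let $\alpha$ and $F\ne0$ be as in Theorem~\ref{thm:main}, and defined over $\Qbar$. Put $g_m=(m,\alpha^m)$.
Let $W$ be an irreducible closed subvariety of $\mathbb A^1\times\mathbb G_m^n$ over $\Qbar$ on which $F$
vanishes, and put $Z(W)=\{m:g_m\in W\}$. We call $W$ \emph{settled} if $Z(W)$ is empty or lies in a
progression contained in $Z(F)$. A point is settled. A \emph{cut} of $W$ is a polynomial of total degree at
most $2d^2$ that does not vanish identically on $W$. A set of cuts \emph{covers} $W$ if every $g_m\in W$ is a
zero of one of them.

\begin{lemma}\label{lem:induction}
If every $W$ that is not settled is covered by at most $B$ cuts, where $B\ge1$, then $Z(F)$ is a union of at
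most $2d(2d^2B)^n$ progressions.
\end{lemma}

\begin{proof}
The components of the intersection of $W$ with the zero set of a cut have dimension $\dim W-1$, and their degrees
sum to at most $2d^2\deg W$. By induction, $Z(W)$ is covered by $(2d^2B)^{\dim W}\deg W$ progressions
contained in $Z(F)$. Apply this to the components of $F=0$.
\end{proof}

Fix $W$, not settled. Let $\cA$ be the smallest progression containing $Z(W)$. Then $\cA\not\subseteq Z(F)$,
so $Z(W)$ has at least two elements. Thus $X$ is not constant on $W$, and every $X-m$ is a cut. Put
\[
 \Lambda=\{e\in\Z^n:Y^e\text{ is constant on }W\}.
\]
Since $W$ is irreducible, $\Z^n/\Lambda$ is torsion-free. For $e\in\Lambda$, the integers $m$ for which
$\alpha^{me}$ equals the value of $Y^e$ on $W$ form a progression, which therefore contains $\cA$.

Let $\cV$ be the space of polynomials of degree at most $\deg_XF$ in $X$ and at most $d$ in $Y$. Consider the
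members of $\cV$ that vanish on $W$ but not at every $g_m$ with $m\in\cA$. One of them is $F$. Choose one,
\[
 G=\sum_{i=1}^kP_i(X)Y^{e_i}\qquad(P_i\ne0,\ e_i\text{ distinct}),
\]
with $t=\sum(\deg P_i+1)$ minimal. Then $t\le(d+1)^{n+1}\le(2d)^{2n}$. Put $\beta_i=\alpha^{e_i}$ and
$u(m)=G(g_m)$. We record four facts.
\begin{enumerate}
\item We have $k\ge2$, since $X$ is not constant on $W$.
\item The $P_i$ have no common zero. Otherwise we could divide $G$ by a linear factor in $X$.
\item The $e_i$ are distinct modulo $\Lambda$. Otherwise some $Y^{e_i}-\gamma Y^{e_j}$ would vanish on $W$ and
along $\cA$, and subtracting $P_i$ times it from $G$ would lower $t$. So every $Y^{e_i}-\gamma Y^{e_j}$ with
$i\ne j$ is a cut.
\item We may assume that the equation of every thin set of zeros of $u$ gives a cut $\sum Q_iY^{e_i}$. Indeed,
if some $(\beta_i/\beta_j)^m$ with $i\ne j$ is constant on $\cA$, then one cut from (3) covers $W$ and we are
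done. If not, then $\sum Q_i(m)\beta_i^m$ is a nonzero exponential polynomial on $\cA$. By the minimality of $t$,
$\sum Q_iY^{e_i}$ does not vanish on $W$.
\end{enumerate}
If $G$ does not involve $X$, then Lemma~\ref{lem:one}(b) and these facts show that $W$ is covered by $(2d)^{Cn}$
cuts. With Lemma~\ref{lem:induction} we obtain the following.

\begin{proposition}\label{prop:pure}
If $F$ and $\alpha$ are algebraic and $F$ does not involve $X$, then $Z(F)$ is a union of at most $(2d)^{Cn^2}$
progressions.\qed
\end{proposition}

\subsection{Conjugates}\label{ss:conj}
We keep $W$ and $G$, and now assume that $s=\deg_XG\ge1$. Let $\cD$ be the set of differences $f-f'$, where each
of $f$ and $f'$ is a sum of $s$ of the $e_i$, with repetition allowed. Then $\#\cD\le(2d)^{2n}$, and
$e_1-e_2\in\cD\setminus\Lambda$.

\begin{proposition}\label{prop:conj}
There is $\Delta\le(2d)^{Cn^2}$ such that $Z(W)$ is covered by at most $\Delta$ sets of the form
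\begin{equation}\label{eq:deg}
 \{m:\alpha^{(m-m_0)e}\text{ has degree at most }\Delta\text{ over }\Q\},\qquad m_0\in\Z,\quad e\in\cD\setminus\Lambda.
\end{equation}
\end{proposition}

\begin{proof}
Let $K$ be a Galois number field containing the $\alpha_i$ and the coefficients of $G$. For
$\sigma\in\operatorname{Gal}(K/\Q)$ let
\[
 R_\sigma(Y,Y')=\operatorname{Res}_X\bigl(G(X,Y),\,G^\sigma(X,Y')\bigr)
\]
be the Sylvester determinant of size $2s$. Its monomials are $Y^fY'^{f'}$, where $f$ and $f'$ are sums of $s$
of the $e_i$, so its degree is at most $2d^2$. For $m\in Z(W)$, the polynomials $G(X,\alpha^m)$ and
$G^\sigma(X,\sigma\alpha^m)$ both vanish at $X=m$. Hence
\begin{equation}\label{eq:res}
 R_\sigma(\alpha^m,\sigma\alpha^m)=0.
\end{equation}
By Proposition~\ref{prop:pure} in $2n$ variables, the solutions of \eqref{eq:res} form at most $B_0$
progressions, for an integer $B_0\le(2d)^{Cn^2}$ independent of $\sigma$.

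We claim that if $m$ and $m+q$ belong to $Z(W)$ and to one of these progressions, then
\begin{equation}\label{eq:rel}
 \alpha^{qe}\,\sigma(\alpha^{qe'})=1\qquad\text{for some $e,e'\in\cD$, not both in $\Lambda$.}
\end{equation}
Let $\mathcal R$ be the group algebra of $(\Z^n/\Lambda)^2$ over $\Qbar$. It is a ring of Laurent polynomials in
two sets of variables, whose monomials we write as $[f][f']'$. Apply the ring homomorphism
\[
 Y^f\mapsto\alpha^{mf}[f],\qquad Y'^f\mapsto\sigma(\alpha^{mf})[f]'.
\]
By fact (3), the images of $G(X,Y)$ and $G^\sigma(X,Y')$ still have degree $s$ in $X$. They involve different
sets of variables, so a common factor in the factorial ring $\mathcal R[X]$ is a unit times a polynomial in
$X$. By facts (2) and (3) it is a unit. Hence the image $\bar R$ of $R_\sigma$ is nonzero.

We have $\alpha^{qe}=1$ for $e\in\Lambda$. So for every $l\in\Z$ we may substitute $[f]\mapsto\alpha^{lqf}$ and
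$[f]'\mapsto\sigma(\alpha^{lqf})$. This sends $\bar R$ to the left side of \eqref{eq:res} at $m+lq$, which is zero.
The sequences $l\mapsto\gamma^l$ for distinct $\gamma\ne0$ are linearly independent. So two distinct monomials of
$\bar R$ have the same value at $l=1$, and this is \eqref{eq:rel}.

Put $\Delta=(B_0+1)^2(\#\cD)^2$, and take any $B_0+1$ elements of $Z(W)$. For each $\sigma$, two of them lie in
one progression. So one choice of the pair and of $(e,e')$ satisfies \eqref{eq:rel} for a proportion at least
$1/\Delta$ of all $\sigma$. If $e'\in\Lambda$, then $e\notin\Lambda$ and $\alpha^{qe}=1$. If $e'\notin\Lambda$,
then all these $\sigma$ agree on $\alpha^{qe'}$, so this number has degree at most $\Delta$.

In both cases our $B_0+1$ elements include $m\ne m'$ such that $\alpha^{(m-m')e}$ has degree at most $\Delta$ for
some $e\in\cD\setminus\Lambda$. A maximal subset of $Z(W)$ without such a pair thus has at most $B_0$ elements.
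Let $m_0$ run through it.
\end{proof}

\begin{lemma}\label{lem:degree}
Let $\gamma\in\Qbar^*$ not be a root of unity, and let $\Delta\ge1$. The integers $q\ne0$ for which $\gamma^q$ has
degree at most $\Delta$ lie in at most $2\Delta^5$ subgroups $g\Z$, each with $h(\gamma^g)\ge c\Delta^{-7}$.
\end{lemma}

\begin{proof}
Let $q$ be such an integer, let $q_0$ be the least positive one, and put $g=\gcd(q,q_0)$. The field
$\Q(\gamma^g)=\Q(\gamma^q,\gamma^{q_0})$ has degree $r\le\Delta$ over $\Q(\gamma^{q_0})$. The relative norm of
$\gamma^g$ is $\zeta\gamma^{gr}$ for a root of unity $\zeta\in\Q(\gamma^g)$. The order $w$ of $\zeta$ satisfies
$\sqrt{w/2}\le\varphi(w)\le\Delta^2$. Since $\gamma^{grw}\in\Q(\gamma^{q_0})$, the choice of $q_0$ gives
$q_0/g\le rw\le2\Delta^5$. So there are at most $2\Delta^5$ values of $g$, and
$h(\gamma^g)\ge h(\gamma^{q_0})/(2\Delta^5)$. Now apply Dobrowolski's theorem.
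\end{proof}

\begin{proposition}\label{prop:cuts}
Every $W$ that is not settled is covered by at most $(2d)^{Cn^2}$ cuts.
\end{proposition}

\begin{proof}
The case $\deg_XG=0$ was treated in \S\ref{ss:cuts}. Otherwise it suffices to cover the part of $Z(W)$ in one set
\eqref{eq:deg}. Write $e=f-f'$ and $\gamma=\alpha^e$.
\begin{itemize}
\item Suppose that $\gamma$ is a root of unity. There are at most $2\Delta^3$ roots of unity of degree at most
$\Delta$, so $\gamma^m$ takes at most $2\Delta^3$ values $\zeta$ on the set. Each $Y^f-\zeta Y^{f'}$ is a cut,
because $e\notin\Lambda$.
\item Suppose that $\gamma$ is not a root of unity. By Lemma~\ref{lem:degree}, the set is covered by $\{m_0\}$ and
at most $2\Delta^5$ progressions $m_0+g\Z$ with $g>0$. As $\gamma$ is a product of $s\le d$ quotients
$\beta_i/\beta_j$, we have $h(\beta^g)\ge h(\gamma^g)/d\ge c\Delta^{-7}/d$. Apply Lemma~\ref{lem:one}(a) to
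$m\mapsto u(m_0+gm)$. It gives at most $(td\Delta)^C$ thin sets and single integers, and each of them yields a cut.
\end{itemize}
The total is at most $(2d)^{Cn^2}$.
\end{proof}

\subsection{Complex coefficients}\label{ss:complex}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For algebraic $F$ and $\alpha$, Lemma~\ref{lem:induction} and Proposition~\ref{prop:cuts} give the theorem, with a
bound $B_1=(2d)^{Cn^3}$. The case $F=0$ is trivial.

In general, fix $R\ge1$. Consider the $\Q$-algebra generated by the coefficients of $F$, the $\alpha_i^{\pm1}$,
and the inverses of the nonzero values $F(m,\alpha^m)$ with $|m|\le R$. By the Nullstellensatz it has a
homomorphism to $\Qbar$. The specialized equation has the same solutions in $[-R,R]$. So $Z(F)$ agrees on $[-R,R]$
with a union of at most $B_1$ progressions.

The progressions and the empty set are exactly the subsets of $\Z$ closed under $(x,y,z)\mapsto x-y+z$. They
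therefore form a compact subset of $\{0,1\}^\Z$. Letting $R\to\infty$ along a suitable sequence, we find that
$Z(F)$ is itself a union of at most $B_1$ progressions.
\end{proof}

\section{Recurrences and orbits: proof of Theorems~A and~B}

\begin{proof}[Proof of Theorem~A]
Write $u_m$ as in \eqref{eq:lrs}, and apply Theorem~\ref{thm:main} to $F=\sum_iP_i(X)Y_i$ with $n=k$ and $d=a$.
If no $\alpha_i/\alpha_j$ with $i\ne j$ is a root of unity, then the $\alpha_i^q$ are distinct for every $q\ge1$.
So $u$ vanishes on no infinite progression, and each progression is a single integer.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $f_1,\dots,f_s$ define $V$. For each $m$ with $A^mx\notin V$, the vectors $\lambda\in\CC^s$ with
$\sum\lambda_if_i(A^mx)=0$ form a hyperplane. Choose $\lambda$ outside these countably many hyperplanes, and put
$f=\sum\lambda_if_i$. Then $A^mx\in V$ if and only if $f(A^mx)=0$.

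Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $A$. By the Jordan form, each coordinate of $A^mx$ equals
$\sum_iP_i(m)\alpha_i^m$ for some polynomials $P_i$ of degree less than $n$. Hence $f(A^mx)=F(m,\alpha^m)$, where
$F$ has degree at most $nd$ in $X$ and at most $d$ in $Y$. Apply Theorem~\ref{thm:main} with $nd$ in place of $d$.
\end{proof}

\section{Remarks}

\begin{remark}\label{rem:lower}
Polynomial growth cannot be avoided. Take $\alpha_i=2^i$. By linear algebra there is a nonzero sequence
\eqref{eq:lrs} with $\deg P_i<a$ that vanishes at $ka-1$ given integers, and its zero set is finite. Likewise, let
$A$ be diagonal with the first $n$ primes as entries, and let $x=(1,\dots,1)$. Some hypersurface of degree at most
$d$ contains $\binom{n+d}n-1$ given points of the orbit, and it contains only finitely many.
\end{remark}

\begin{remark}
The exponent $n^3$ is a product of three factors $n$. One comes from the number of monomials, one from the
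induction for a resultant, and one from the induction for $F$. We do not know whether the bound in Theorem~A can be
made linear in $a$ for fixed $k$, or the bound in Theorem~B of order $d^n$ for fixed $n$.
\end{remark}

\begin{remark}
All three theorems hold over every field of characteristic zero, since the data generate a field that embeds in
$\CC$. The proof bounds the number of progressions. It does not locate them, because Lemma~\ref{lem:chain} gives no
bound for an individual $m$.
\end{remark}

\end{document}
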